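\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\la}{\lambda}
\newcommand{\mf}{\mathfrak}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[]{Affine Demazure modules and equations of nilpotent symmetric matrices}
\author{Claude}
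\date{Autonomous unpublished manuscript}

\begin{abstract}
We find generators for the ideal of every nilpotent orbit closure of symmetric matrices, in any characteristic other than two. The proof rests on a Littlewood identity for matrices of power series, whose terms are Cartan components in tensor squares of level one Demazure modules. We also show that the arc spaces of symmetric determinantal varieties are integral, and prove the first fundamental theorem for the arc spaces of the special orthogonal groups.
\end{abstract}

\maketitle

\section{Introduction}
Let $\kk$ be an algebraically closed field of characteristic different from $2$, and let $\rho=(\rho_1\geq\dots\geq\rho_n\geq 0)$ be a partition of $n$. By the theory of elementary divisors, an $n\times n$ matrix $Y$ is nilpotent with Jordan type dominated by $\rho$ exactly when
\begin{equation}\label{eq:divisibility}
\text{each $j\times j$ minor of $t-Y$ is divisible by }\ t^{\,\rho_{n-j+1}+\dots+\rho_n}\qquad(1\leq j\leq n).
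\end{equation}
These equations were proposed by Tanisaki \cite{Ta}, after work of De Concini and Procesi \cite{DP81}. Weyman \cite{We} proved in characteristic zero that they generate the ideal of the closure of the conjugacy class (see also \cite{MWY}).

For symmetric matrices, the conjugacy classes are replaced by the nilpotent orbits of $O_n$, whose closures are seldom normal \cite{Tr}. As far as we know, their ideals have been determined only for special $\rho$. The case $\rho=(n)$ goes back to Kostant and Rallis \cite{KR}. The case $\rho_1\leq 2$ underlies a conjecture of Pappas on local models of unitary Shimura varieties \cite{Pa,PR}, which has recently been proved by Luo \cite{Lu}. There is a related gap in the invariant theory of arc spaces. Linshaw and Song \cite{LS} established the fundamental theorems for the general linear, symplectic and special linear groups, and left the orthogonal groups open.

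In this paper, we prove that \eqref{eq:divisibility} generates the ideal of the orbit closure of symmetric matrices for every $\rho$ (Theorem \ref{thm:nilpotent}). This follows from a description of the prime ideals of all the orbit closures of $GL_n(\kk[[t]])$ on symmetric matrices over $\kk[[t]]$ (Theorem \ref{thm:main}). The same method gives the first fundamental theorem for arcs of $SO_r$, and all the relations among the coefficients of inner products (Corollaries \ref{cor:FFT} and \ref{cor:SFT}).

We also obtain an analogue of a result of Choi and Kwon \cite{CK}. They let $GL_n$ act diagonally on the Cauchy decomposition, and keep only the Cartan components $B(2\la)\subset B(\la)\otimes B(\la)$. These consist of the pairs of Lakshmibai-Seshadri paths with $\tau(\pi_1)\geq\iota(\pi_2)$. They account exactly for the lower triangular matrices, that is, for the monomials in the entries of a symmetric matrix. Over $\kk[[t]]$ the Cauchy decomposition becomes a filtration \cite{FKM}, built from pairs of level one affine Demazure modules. We show that the Cartan components, which are now Demazure modules of level two, again account exactly for the symmetric matrices (Corollary \ref{cor:Littlewood}). Our argument is algebraic rather than bijective. It realizes the Cartan components by products of two Pl\"ucker coordinates, and recognizes them by conditions on $2\times 2$ blocks. Each piece of the resulting filtration is dual to a free module over a ring of symmetric polynomials, and this freeness controls the divisibility of minors by powers of $t$.

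Several ingredients have precedents. At $t=0$ the filtration is that of De Concini and Procesi \cite{DP76}. For a constant level in characteristic zero, the modules $\D_\la$ below and their freeness are due to Dumanski, Feigin and Finkelberg \cite{DF,DFF}. The use of simple roots alone parallels Naoi's presentation of fusion products \cite{Na}.

\section{Demazure modules and path model}

\subsection{Functions on arcs}\label{sec:arcs}
Fix $n\geq 2$, and put $\OO=\kk[[t]]$. For a finite-dimensional space $E$, let $E(\OO)=E\otimes\OO$. A polynomial $f$ on $E$ has \emph{coefficients} $f^{(d)}$, which are the functions on $E(\OO)$ given by $f(v)=\sum_d f^{(d)}(v)t^d$. Let $\kk[E(\OO)]$ be the polynomial ring on the coefficients of a basis of $E^*$. It is graded by degree, and also by the \emph{$t$-degree}, for which $f^{(d)}$ has degree $d$. The bigraded pieces are finite-dimensional. We write $U^\vee$ for the graded dual of $U$ with respect to $t$-degree.

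The homogeneous elements of degree $m$ in $\kk[E(\OO)]$ are the functions
\begin{equation}\label{eq:duality}
v\longmapsto \xi\big(v(z_1)\otimes\dots\otimes v(z_m)\big),\qquad \xi\in \big(E^{\otimes m}[z_1,\dots,z_m]\big)^\vee .
\end{equation}
Since $\kk$ is infinite, these tensors span the $S_m$-invariants as $v$ runs over $E[t]$. The same holds for functions of several arguments.

Let $\M$ be the set of $n\times n$ matrices over $\OO$, and let $G=GL_n(\OO)$. We denote the columns of $g\in\M$ by $g_1,\dots,g_n$. Put $P=\kk[\M]=\bigoplus_{\nu\in\Z_+^n} P_\nu$, where $P_\nu$ has degree $\nu_a$ in $g_a$. In a character, $q$ records the $t$-degree and $x_a$ the degree in the $a$-th row.

Let $A(\nu)$ be the ring of polynomials in $y_{a,i}$ ($1\leq a\leq n$, $1\leq i\leq\nu_a$) which are symmetric in $i$ for each $a$. Its spectrum is the space of tuples $(f_1,\dots,f_n)$ of monic polynomials of degrees $\nu_1,\dots,\nu_n$. It is spanned by the elements $[b]=\prod_{a,i}b_a(y_{a,i})$, where $b=\diag(b_1,\dots,b_n)$ has entries in $\kk[t]$. By \eqref{eq:duality}, $P_\nu$ is an $A(\nu)$-module with
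\begin{equation}\label{eq:torus}
([b]F)(g)=F(gb).
\end{equation}

\subsection{Demazure modules}
Let $\cP_n$ be the set of partitions with at most $n$ parts, and let $\omega_j=(1^j,0^{n-j})$. Fix \emph{levels} $\ell_1,\dots,\ell_n\in\{1,2\}$. For $\la=\sum_j m_j\omega_j\in\cP_n$, put
\[
\nu(\la)=\sum_j\ell_jm_j\omega_j,\qquad (q)_\la=\prod_{j=1}^n\prod_{i=1}^{m_j}(1-q^i).
\]
Let $\psi_j(g)=(g_1\wedge\dots\wedge g_j)^{\otimes\ell_j}$, and let $V_j$ be the span of its values on matrices over $\kk$. Thus $V_j^*$ is the part of degree $\ell_j$ in the Pl\"ucker algebra of the Grassmannian of $j$-planes. Put $V_\la=\bigotimes_jV_j^{\otimes m_j}$.

Let $L_0=\OO^n$. The stabilizer in $G$ of the lattice $t^{-\la}L_0$ is
\[
H_\la=\{\,h\in G \mid h_{ba}\in t^{\la_a-\la_b}\OO\ \ (a<b)\,\}.
\]
It has the character $\chi_\la(h)=\prod_j p_j(h(0))^{\ell_jm_j}$, where $p_j$ is the leading principal $j\times j$ minor. Put
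\[
\Gamma_\la=\{\,F\in\kk[G]\mid F(gh)=\chi_\la(h)F(g)\ \ (g\in G,\ h\in H_\la)\,\}.
\]
The next lemma is a form of the factorization of affine Demazure modules (cf.~\cite{FL}).

\begin{lem}\label{lem:dimension}
We have $\dim\Gamma_\la=\dim V_\la$, and $\ch\Gamma_\la$ does not depend on $\kk$.
\end{lem}
\pf
Let $j_1,\dots,j_m$ list each $j$ exactly $m_j$ times, beginning with the $m'$ terms of level two. Let $\mathcal X$ be the variety of chains of lattices $L_0\subset L_1\subset\dots\subset L_m$ with $tL_s\subset L_{s-1}$ and $\dim L_s/L_{s-1}=j_s$. It is a tower of Grassmannian bundles. The chain $L_s=t^{-\omega_{j_1}-\dots-\omega_{j_s}}L_0$ has stabilizer $H_\la$, and its orbit is open by a dimension count. The space $\Gamma_\la$ consists of the sections over this orbit of the globally generated line bundle
\[
\LL=\bigotimes_s\det(L_s/L_{s-1})^{-\ell_{j_s}}=\det(L_{m'}/L_0)^{-1}\otimes\det(L_m/L_0)^{-1}.
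\]

We claim that these sections extend to $\mathcal X$. The bundle $\LL$ comes from the variety $\mathcal Y$ of pairs $(L_{m'},L_m)$, in which $G/H_\la$ is again open. It is enough to show that its complement in $\mathcal Y$ has codimension at least two, for then the sections extend to the normalization of $\mathcal Y$.

Put $\la'=\omega_{j_1}+\dots+\omega_{j_{m'}}$ and $\la''=\la-\la'$. Stratify $\mathcal Y$ by the relative positions of $(L_0,L_{m'})$ and $(L_{m'},L_m)$. All the strata have even codimension, and the open one consists of the pairs
\[
(gt^{-\la'}L_0,\ gt^{-\la'}g't^{-\la''}L_0)\qquad (g,g'\in G).
\]
Such a pair lies in $G/H_\la$ if $g'\in H_{\la'}^\T H_{\la''}$. Suppose that $p_i(g')$ is a unit for all $i$ except possibly $i=j$. Then $g'$ is the product of a lower triangular matrix, a $2\times2$ block in positions $j,j+1$, and an upper triangular matrix, all in $G$. The block lies in $H_{\la'}^\T$ or in $H_{\la''}$, because $\omega_j$ occurs in at most one of $\la'$ and $\la''$. So the complement of the orbit in the open stratum is contained in the locus where two of the $p_i(g'(0))$ vanish. This proves the claim, and $\Gamma_\la=H^0(\mathcal X,\LL)$.

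Concatenating Bott-Samelson resolutions of the successive Grassmannians gives a birational morphism onto $\mathcal X$ from a Bott-Samelson variety of the affine flag variety. In positive characteristic the latter is globally $F$-regular (\cite{Ca}, following \cite{LRT}), and this property passes to the normal variety $\mathcal X$ \cite{LRT}. A globally generated line bundle on a globally $F$-regular projective variety has no higher cohomology \cite{Sm}. Thus $H^{>0}(\mathcal X,\LL)=0$, also in characteristic zero by semicontinuity. So $\ch\Gamma_\la$ is an equivariant Euler characteristic, and is independent of $\kk$.

Finally, the $s$-th step of the tower is a Grassmannian bundle of $\mathcal E=t^{-1}L_{s-1}/L_{s-1}$. Since $t^{-1}L_{s-1}/t^{-1}L_0\cong L_{s-1}/L_0$, the class of $\mathcal E$ in $K$-theory is that of a trivial bundle. The derived direct image of $\det(L_s/L_{s-1})^{-\ell_{j_s}}$ is a Schur functor of $\mathcal E^*$, so its class is that of a trivial bundle of rank $\dim V_{j_s}$. By the projection formula, $\chi(\mathcal X,\LL)=\dim V_\la$.
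\qed

\subsection{Path model}
For $\la\in\cP_n$, there is a unique level one fundamental weight $\Lambda$ of $\widehat{\mf{sl}}_n$ whose Weyl group orbit contains a weight $\eta$ with classical part $w_0\la$. Let $\B_\la$ be the set of Lakshmibai-Seshadri paths $\pi$ of class $\Lambda$ with $\iota(\pi)\leq\eta$. Here $\iota(\pi)$ and $\tau(\pi)$ are the initial and final directions, compared in the Bruhat order. If $\pi(1)=\eta+\beta+d\delta$ with $\beta$ in the root lattice of $\mf{sl}_n$, we put $e(\pi)=q^dx^{w_0\la+\beta}$.

Suppose that all the levels are equal to $\ell$. In characteristic zero, $\Gamma_\la$ is then dual to the Demazure module of extremal weight $\ell\eta$ \cite{Ku}. Its character is the generating function of the paths of class $\ell\Lambda$ with initial direction at most $\ell\eta$ \cite{Li}. For $\ell=2$ we cut each path at time $1/2$, as in \cite{CK}. The two halves are arbitrary paths of class $\Lambda$, subject only to an inequality where they meet. Hence $\ch\Gamma_\la$ is equal to
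\begin{equation}\label{eq:Cartan}
D_\la(x;q)=\sum_{\substack{\pi_1,\pi_2\in\B_\la\\ \tau(\pi_1)\geq\iota(\pi_2)}}e(\pi_1)e(\pi_2).
\end{equation}

\section{Symmetric matrices of power series}

\subsection{Cartan components}
Let $C\subset P$ be the subalgebra generated by the coefficients of the coordinates of $\psi_1,\dots,\psi_n$. We have $C=\bigoplus_\la C_\la$, where $C_\la=C\cap P_{\nu(\la)}$.

Fix $\la$, and put $\nu=\nu(\la)$. Take variables $z=(z_{j,i})$ with $1\leq i\leq m_j$, and define
\[
\Psi_\la(g)=\bigotimes_{j,i}\psi_j\big(g(z_{j,i})\big)\in V_\la[z]
\]
for a matrix $g$ over $\kk[t]$. Let $\D_\la$ be the $\kk$-span of these elements. It is graded, as one sees by rescaling $t$, and $C_\la=\D_\la^\vee$ by \eqref{eq:duality}.

Let $A_\la=A(m_1,\dots,m_n)$, written in the variables $z$, and let $\mf m$ be its ideal of elements without constant term. For $1\leq a\leq n$, consider in $\operatorname{Spec}A(\nu)$ the condition
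\begin{equation}\label{eq:divisors}
f_a=f_{a+1}h_a^{\ell_a}\quad\text{for some monic $h_a$ of degree $m_a$},
\end{equation}
where $f_{n+1}=1$. Since $2$ is invertible, the coefficients of $h_a$ are polynomials in those of $f_a$ and $f_{a+1}$. So \eqref{eq:divisors} defines a closed subscheme, on which $h_a$ and the $f_c$ with $c\neq a$ are free coordinates. Let $\mf a_a$ be its ideal. The intersection of these $n$ subschemes is the affine space of tuples $(h_1,\dots,h_n)$, so that
\begin{equation}\label{eq:A}
A(\nu)/(\mf a_1+\dots+\mf a_n)=A_\la .
\end{equation}
The image of $[b]$ is $\prod_{j,i}(b_1\cdots b_j)(z_{j,i})^{\ell_j}$, which is also the ratio of $\Psi_\la(gb)$ to $\Psi_\la(g)$. Hence $\D_\la$ is an $A_\la$-submodule of $V_\la[z]$, compatibly with \eqref{eq:torus}.

For a $2\times2$ matrix $u$ over $\OO$ with columns $u_1,u_2$, let $\varphi_a(u)\in\M$ have the block $u$ in positions $a,a+1$ and agree with the identity elsewhere. We consider the following conditions on $F\in P$, each required for all $g\in\M$:
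\begin{itemize}
\item[(R$_a$)] for $a<n$, the function $u\mapsto F(g\varphi_a(u))$ is a polynomial in the coefficients of $u_1^{\otimes\ell_a}$ and $\det u$,
\item[(R$_n$)] the function $b\mapsto F(g\diag(1,\dots,1,b))$ is a polynomial in the coefficients of $b^{\ell_n}$.
\end{itemize}

\begin{prop}\label{prop:Cartan}
For $\la\in\cP_n$, the following hold.
\begin{itemize}
\item[(1)] An element of any $P_\nu$ lies in $C$ if and only if it satisfies {\rm (R$_1$), \dots, (R$_n$)}.
\item[(2)] The $A_\la$-module $\D_\la$ is free of rank $\dim V_\la$, and $\ch C_\la=\ch\Gamma_\la/(q)_\la$.
\item[(3)] For $c\in\Z_+^n$ and $z^c=\prod_{j,i}z_{j,i}^{c_j}$, we have $\D_\la\cap z^cV_\la[z]=z^c\D_\la$.
\end{itemize}
\end{prop}
\pf
Let $\widehat C\subset P_\nu$ be the space of solutions of (R$_1$), \dots, (R$_n$). If it is nonzero, then comparing degrees shows that $\nu=\nu(\la)$ for some $\la$. The coefficients of each $\psi_j$ satisfy the conditions, so $C_\la\subset\widehat C$. The conditions are preserved by rescaling $t$ and by right translation by diagonal matrices. Thus $\widehat C$ is a graded $A(\nu)$-submodule of $P_\nu$.

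\emph{Step 1. The ring $A(\nu)$ acts on $\widehat C$ through $A_\la$.}
Fix $F\in\widehat C$, $g\in\M$ and $a<n$. The linear form $\theta(\alpha)=(\alpha F)(g)$ on $A(\nu)$ satisfies $\theta([b])=F(gb)$. Fix the entries $b_c$ with $c\neq a,a+1$. By (R$_a$), $F(gb)$ is a polynomial of degree $m_a$ in the coefficients of $b_a^{\ell_a}$ and of degree $\nu_{a+1}$ in those of $b_ab_{a+1}$. So it depends linearly on
\[
\prod_{i\leq m_a}b_a(z_{a,i})^{\ell_a}\prod_{i\leq\nu_{a+1}}(b_ab_{a+1})(y_{a+1,i}).
\]
This product is the restriction to the subscheme \eqref{eq:divisors} of the factors of $[b]$ involving $b_a$ and $b_{a+1}$. Hence $\theta(\mf a_a)=0$, and so $\mf a_aF=0$. Likewise (R$_n$) gives $\mf a_nF=0$. Now apply \eqref{eq:A}.

\emph{Step 2. If $F\in\widehat C$ and $\mf mF=0$, then $F\in\Gamma_\la$.}
The hypothesis says that $F(gb)=F(g)\prod_ab_a(0)^{\nu_a}$ for diagonal $b$. By (R$_a$), $F$ is right invariant under $\varphi_a(u)$ for upper unitriangular $u$. For $v\in\OO$, let $u(v)$ be the lower unitriangular $2\times 2$ matrix with entry $v$. We claim that
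\begin{equation}\label{eq:root}
F\big(g\varphi_a(u(t^{m_a}v))\big)=F(g).
\end{equation}

We may assume that $v\in\kk[t]$. Let $\Psi'$, $\D'$ and $\mf m'$ be the objects defined above for $n=2$, with levels $(\ell_a,1)$ and multiplicities $(m_a,\nu_{a+1})$. By (R$_a$), we have $F(g\varphi_a(u))=\xi(\Psi'(u))$ for some $\xi\in(\D')^\vee$. The behavior of $F$ under diagonal matrices shows that $\xi(\mf m'\D')=0$. Now
\[
\Psi'\Big(u\big(v\cdot\textstyle\sum_{d<m_a}\epsilon_dt^d\big)\Big)
\]
is a polynomial in the $\epsilon_d$ with coefficients in $\D'$. Substitute the elements $\epsilon_d\in\mf m'$ defined by
\[
\sum_{d<m_a}\epsilon_dt^d=t^{m_a}-\prod_{i}(t-z_{1,i}).
\]
The left-hand side agrees with $t^{m_a}$ at each $t=z_{1,i}$, so the result is $\Psi'(u(t^{m_a}v))$. This element is therefore congruent to $\Psi'(1)$ modulo $\mf m'\D'$, which proves \eqref{eq:root}.

Taking commutators, we find that $F$ is right invariant under all the unipotent elementary matrices in $H_\la$. These and the diagonal matrices generate $H_\la$, so $F\in\Gamma_\la$.

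\emph{Step 3.}
Put $N=\dim V_\la$. By Step 2, Lemma \ref{lem:dimension} and the graded Nakayama lemma, there are surjections of $A_\la$-modules
\[
A_\la^{\oplus N}\longrightarrow\widehat C^{\,\vee}\longrightarrow\D_\la .
\]
Let $\zeta$ be a value of $z$ with distinct coordinates. By interpolation the matrices $g(\zeta_{j,i})$ can be chosen independently, so
\begin{equation}\label{eq:evaluation}
\text{evaluation at $\zeta$ maps $\D_\la$ onto $V_\la$.}
\end{equation}
Thus $\D_\la$ has rank at least $N$, and both surjections are isomorphisms. It follows that $\widehat C=C_\la$, and that the dual of $\D_\la/\mf m\D_\la$ is all of $\Gamma_\la$. This proves (1) and (2).

For (3), choose an $A_\la$-basis $v_1,\dots,v_N$ of $\D_\la$, and let $\Theta\in\kk[z]$ be its determinant in a basis of $V_\la$. By \eqref{eq:evaluation}, no variable divides $\Theta$. If $\sum_s\alpha_sv_s\in z^cV_\la[z]$, then $z^c$ divides each $\Theta\alpha_s$ by Cramer's rule. Hence $\alpha_s\in z^cA_\la$.
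\qed

\subsection{Initial forms}
For $0\neq f\in P$, let $\ini(f)$ be its nonzero component in $P_\nu$ with $\nu$ lexicographically largest. We have $\ini(ff')=\ini(f)\ini(f')$.

\begin{lem}\label{lem:rank one}
Let $f\neq0$ be a homogeneous polynomial function of a $2\times2$ matrix $u$ over $\OO$ which is right invariant under $SO_2(\OO)$. Then $\ini(f)$ is a polynomial in the coefficients of $u_1^{\otimes2}$ and $\det u$.
\end{lem}
\pf
The invariants of $\OO^\times$ on arcs of vectors and covectors of $GL_1$ are generated by the coefficients of their products \cite[Part I]{LS}. Since $SO_2\cong GL_1$, this says that $f$ is a polynomial in the coefficients of $uu^\T$ and $\det u$.

Consider $X=\left(\begin{smallmatrix}\alpha&\beta\\ \beta&\gamma\end{smallmatrix}\right)$ over $\OO$. Give $\alpha^{(d)},\beta^{(d)},\gamma^{(d)}$ the positions $2d,2d+1,2d+2$. Choose a term order which, in a fixed bidegree, prefers the smaller sum of squares of positions. The leading monomials of the coefficients of $\det X$ are $(\beta^{(d)})^2$ and $\alpha^{(d+1)}\gamma^{(d)}$ for $d\geq0$. They are pairwise coprime, so these coefficients form a Gr\"obner basis. They do not involve $\alpha^{(0)}$, which is therefore a nonzerodivisor in the quotient ring. After inverting $\alpha^{(0)}$, the equations just say that $\gamma=\beta^2/\alpha$. Since units of $\OO$ are squares, the standard monomials are linearly independent on the matrices $u_1u_1^\T$ with $u_{11}$ a unit.

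Using $\det(uu^\T)=(\det u)^2$ repeatedly, write $f=\sum_Mf_M(uu^\T)\,M$. Here $M$ runs over the monomials in the coefficients of $\det u$, and $f_M$ is a combination of standard monomials. Let $d$ be the least degree of an $M$ with $f_M\neq0$. Then $f$ has no component of degree less than $d$ in $u_2$, and its component of degree $d$ is
\[
\sum_{\deg M=d}f_M(u_1u_1^\T)\,M .
\]
This is nonzero, because $\det u$ can take any value once $u_1$ is fixed with $u_{11}$ a unit. So it is equal to $\ini(f)$.
\qed\vskip 2mm

Let $\Sy\subset\M$ be the set of symmetric matrices, and put $R=\kk[\Sy]$. Every element of $\Sy\cap G$ is of the form $gg^\T$. So $f\mapsto f(gg^\T)$ embeds $R$ in $P$.

\begin{prop}\label{prop:initial}
Let $f\in P$ be nonzero and homogeneous. Then $\ini(f)\in C$ in each of the following cases:
\begin{itemize}
\item[(1)] $f\in R$, and all the levels are $2$,
\item[(2)] $f$ depends only on the first $r$ columns and is right invariant under $SO_r(\OO)$, and the levels are $\ell_a=2$ for $a<r$ and $\ell_a=1$ for $a\geq r$.
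\end{itemize}
\end{prop}
\pf
Put $r=n$ in case (1). We apply Proposition \ref{prop:Cartan}(1) to $F=\ini(f)\in P_\nu$. In case (1), $F$ depends on $g_n$ polynomially through $g_ng_n^\T$, which gives (R$_n$). In case (2), the conditions (R$_a$) with $a\geq r$ are immediate.

Let $a<r$. Let $f'$ be the sum of the components of $f$ which have degree $\nu_c$ in $g_c$ for all $c\neq a,a+1$. For fixed $g$, the function $u\mapsto f'(g\varphi_a(u))$ is homogeneous and invariant under $SO_2(\OO)$. Its degree in $u_1$ is at most $\nu_a$, and its component of that degree is $F(g\varphi_a(u))$. So this component is either zero or the initial form, and Lemma \ref{lem:rank one} gives (R$_a$).
\qed

\begin{cor}\label{cor:FFT}
Let $SO_r(\OO)$ act by right multiplication on the $n\times r$ matrices $g$ over $\OO$. The ring of invariants is generated by the coefficients of the entries of $gg^\T$ and of the $r\times r$ minors of $g$.
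\end{cor}
\pf
We may assume that $n\geq r$, by adding rows and afterwards setting them equal to zero. By Proposition \ref{prop:initial}(2), the initial form of a homogeneous invariant is a polynomial in the coefficients of $\psi_1,\dots,\psi_r$. The coordinates of $\psi_r$ are the maximal minors of $g$. For $j<r$, the coefficients of $\psi_j$ are the initial forms of those of $\wedge^j(gg^\T)$, by the Cauchy-Binet formula. Subtract the corresponding polynomial in the proposed generators, and use induction on the lexicographic order.
\qed

\subsection{Orbit closures and Littlewood identity}
From now on all the levels are $2$. Let $\mu_1\leq\dots\leq\mu_n$ be elements of $\Z_+\cup\{\infty\}$. Put $c_j=\mu_1+\dots+\mu_j$ and $t^\mu=\diag(t^{\mu_1},\dots,t^{\mu_n})$. We agree that $t^\infty=q^\infty=z_{j,i}^\infty=0$ and $\infty\cdot0=0$. Let $I_\mu\subset R$ be the ideal generated by the coefficients of $t^d$ with $d<c_j$ in the $j\times j$ minors, for $1\leq j\leq n$.

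We come now to the theorem from which the remaining results follow.

\begin{thm}\label{thm:main}
The ideal $I_\mu$ is prime, and it is the ideal of the orbit $\{\,gt^\mu g^\T\mid g\in G\,\}$. Moreover,
\[
\ch(R/I_\mu)=\sum_{\la\in\cP_n}q^{\la_1\mu_1+\dots+\la_n\mu_n}\,\frac{D_\la(x;q)}{(q)_\la}.
\]
\end{thm}
\pf
Let $\phi:R\to P$ send $f$ to $f(gt^\mu g^\T)$. Its kernel is prime, and it is the ideal of the orbit. For a set $K$ of $j$ indices, let $g_K$ be the exterior product of the corresponding columns. Then
\begin{equation}\label{eq:Binet}
\wedge^j(gt^\mu g^\T)=\sum_Kt^{\sum_{a\in K}\mu_a}\,g_K\otimes g_K .
\end{equation}
This shows that $I_\mu\subset\ker\phi$. With $\mu=0$, it also shows that $\wedge^jX\in V_j(\OO)$ for all $X\in\Sy$. So each $\xi\in V_\la[z]^\vee$ defines an element
\[
f_\xi(X)=\xi\Big(\bigotimes_{j,i}(\wedge^jX)(z_{j,i})\Big)
\]
of $R$. These elements form the span $R_\la$ of the products of coefficients of minors which have $m_j$ factors of size $j$ for each $j$. Define $R_{\leq\la}$ and $R_{<\la}$ by summing over the partitions of the same size, in the lexicographic order. This gives a finite filtration of each homogeneous part of $R$.

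The term of \eqref{eq:Binet} with the largest column degrees is $t^{c_j}\psi_j(g)$. Hence
\begin{equation}\label{eq:leading}
\phi(f_\xi)\equiv\xi\big(z^c\,\Psi_\la(g)\big)\quad\text{modulo }\bigoplus_{\nu<2\la}P_\nu .
\end{equation}
In particular, taking $\mu=0$, every nonzero element of $C_\la$ is the initial form of an element of $R_\la$. By Proposition \ref{prop:initial}(1) and induction on the lexicographic order, a homogeneous $f\in R$ with $\ini(f)\in P_{2\kappa}$ lies in $R_{\leq\kappa}$. Therefore
\begin{equation}\label{eq:straightening}
\xi(\D_\la)=0\quad\Longrightarrow\quad f_\xi\in R_{<\la}.
\end{equation}

Now suppose that $f\in R_{\leq\la}$, and that the component of $\phi(f)$ in $P_{2\la}$ vanishes. We claim that $f\in R_{<\la}+I_\mu$. We may assume that $f=f_\xi$. By \eqref{eq:leading} and Proposition \ref{prop:Cartan}(3), $\xi$ vanishes on $\D_\la\cap z^cV_\la[z]$. So we can write $\xi=\xi'+\xi''$, where $\xi'$ vanishes on $\D_\la$ and $\xi''$ vanishes on $z^cV_\la[z]$. Then $f_{\xi'}\in R_{<\la}$ by \eqref{eq:straightening}. The form $\xi''$ only involves monomials in which some $z_{j,i}$ has exponent less than $c_j$, so $f_{\xi''}\in I_\mu$. This proves the claim.

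Descending through the filtration, the claim gives $\ker\phi=I_\mu$. It also shows that taking the component of $\phi(f)$ in $P_{2\la}$ identifies
\[
(R_{\leq\la}+I_\mu)/(R_{<\la}+I_\mu)\cong(z^c\D_\la)^\vee .
\]
The degree of $z^c$ is $\sum_jc_jm_j=\sum_a\la_a\mu_a$. The character formula now follows from Proposition \ref{prop:Cartan}(2) and \eqref{eq:Cartan}.
\qed\vskip 2mm

The choices $\mu=(0^r,\infty^{n-r})$ and $\mu=0$ give the next two corollaries.

\begin{cor}\label{cor:SFT}
The arc scheme of the variety of symmetric $n\times n$ matrices of rank at most $r$ is integral. For an $n\times r$ matrix $g$ over $\OO$, the ideal of relations among the coefficients of $gg^\T$ is generated by the coefficients of its $(r+1)\times(r+1)$ minors.
\end{cor}

\begin{cor}\label{cor:Littlewood}
We have
\[
\prod_{d\geq0}\ \prod_{1\leq b\leq a\leq n}\frac1{1-q^dx_ax_b}
=\sum_{\la\in\cP_n}\frac1{(q)_\la}
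\sum_{\substack{\pi_1,\pi_2\in\B_\la\\ \tau(\pi_1)\geq\iota(\pi_2)}}e(\pi_1)e(\pi_2).
\]
\end{cor}

\begin{rem}{\rm
At $q=0$, Corollary \ref{cor:Littlewood} is the classical Littlewood identity in the form obtained in \cite{CK}. If the condition $\tau(\pi_1)\geq\iota(\pi_2)$ is dropped, then the product extends over all pairs $(a,b)$, by the Cauchy identity for $q$-Whittaker polynomials (cf.~\cite{FKM}).
}
\end{rem}

\section{Nilpotent symmetric matrices}
In this section, we return to symmetric matrices over $\kk$. Let $\operatorname{Sym}_n$ be the space of such matrices $Y$ of size $n$. For a partition $\rho$ of $n$, let $J_\rho\subset\kk[\operatorname{Sym}_n]$ be the ideal given by \eqref{eq:divisibility}. It is generated by the coefficients of $t^d$ with $d<\rho_{n-j+1}+\dots+\rho_n$ in the $j\times j$ minors of $t-Y$, for $1\leq j\leq n$.

\begin{thm}\label{thm:nilpotent}
The ideal $J_\rho$ is radical. It is the ideal of the closure of the set of nilpotent symmetric matrices of Jordan type $\rho$.
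\end{thm}
\pf
Put $\mu=(\rho_n,\dots,\rho_1)$, and let $\overline\Sy$ and $\overline G$ be the reductions of $\Sy$ and $G$ modulo $t^{n+1}$. The generators of $I_\mu$ are functions on $\overline\Sy$. By Theorem \ref{thm:main}, they define an integral $\overline G$-stable subscheme $Z\subset\overline\Sy$. Consider the morphism of smooth varieties
\[
\sigma:\overline G\times\operatorname{Sym}_n\longrightarrow\overline\Sy,\qquad (g,Y)\longmapsto g(t-Y)g^\T .
\]
Its differential at $(1,Y)$ sends $(U,Y')$ to $U(t-Y)+(t-Y)U^\T-Y'$. The image contains the constant symmetric matrices. For $S\in\operatorname{Sym}_n$ and $1\leq d\leq n$, the choice $U=\frac12St^{d-1}$ gives $St^d$ plus a term of degree $d-1$. By induction on $d$ the differential is surjective, and by equivariance $\sigma$ is smooth.

As schemes, $\sigma^{-1}(Z)=\overline G\times V(J_\rho)$. This is smooth over $Z$, so $V(J_\rho)$ is reduced. Let $Z^\circ\subset Z$ be the open subset on which, for each $j$, some $j\times j$ minor has order exactly $c_j$. It contains $t^\mu$, so it is dense. Since a smooth morphism is open, $\sigma^{-1}(Z^\circ)$ is dense in $\sigma^{-1}(Z)$. Finally, $t-Y$ lies in $Z^\circ$ exactly when $Y$ is nilpotent of Jordan type $\rho$.
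\qed\vskip 2mm

For $e=2$, the following statement is the reducedness underlying Pappas's conjecture, which was established in \cite{Lu}.

\begin{cor}
Let $e\geq1$ and $0\leq s\leq n$. The closed subscheme of $\operatorname{Sym}_n$ defined by
\[
Y^e=0,\qquad \wedge^{s+1}Y=0,\qquad \det(t-Y)=t^n
\]
is reduced.
\end{cor}
\pf
Let $J$ be its ideal. The sequence $c_j=\max\{0,\ j-s,\ n-e(n-j)\}$ is convex and weakly increasing, with $c_0=0$ and $c_n=n$. So $c_j=\rho_{n-j+1}+\dots+\rho_n$ for a partition $\rho$ of $n$.

Modulo $J$, a $j\times j$ minor of $t-Y$ with $j>s$ is divisible by $t^{j-s}$. By Jacobi's identity, every $j\times j$ minor is also $\pm t^n$ times a minor of size $n-j$ of $(t-Y)^{-1}=\sum_{i<e}Y^it^{-i-1}$. So its order is at least $n-e(n-j)$. Hence $J_\rho\subset J$.

Conversely, a matrix of Jordan type $\rho$ satisfies $Y^e=0$, because $\rho_1=c_n-c_{n-1}\leq e$. Its rank is the largest $j$ with $c_j=0$, which is at most $s$. By Theorem \ref{thm:nilpotent} we have $J\subset J_\rho$, so $J=J_\rho$ is radical.
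\qed

\begin{rem}{\rm
The assumption on the characteristic cannot be removed. For $n=2$ and $\rho=(2)$ in characteristic two, $J_\rho$ is generated by $Y_{11}+Y_{22}$ and $(Y_{11}+Y_{12})^2$.
}
\end{rem}

\end{document}
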